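\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{On the irrationality exponents in a field of Mahler numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we extend Roth's theorem from the algebraic numbers to a field of infinite transcendence degree. For a fixed base $b$, this field contains the paperfolding, Thue--Morse and Stern numbers, and we prove that every irrational real number in it has irrationality exponent $2$. We first show, by a $2$-adic argument, that the nonzero Hankel determinants occur with bounded gaps for every irrational integer series satisfying a first order $2$-Mahler equation with a parity condition. We then use Borel's fixed point theorem to pass from these series to the whole field.
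\end{abstract}

\maketitle

\section{Introduction}

For an irrational real number $\xi$, the \emph{irrationality exponent} $\mu(\xi)$ is the infimum of all $\mu$ such that
\begin{equation*}
\Big|\xi-\frac pq\Big|\geq\frac1{q^{\mu}}
\end{equation*}
for all but finitely many fractions $p/q$. It is at least $2$, and Roth \cite{R55} proved that it equals $2$ when $\xi$ is algebraic. The exponents of $\xi$ and $\eta$ do not determine those of $\xi+\eta$, $\xi\eta$ or $\xi^2$. It is therefore a notable feature of Roth's theorem that it holds throughout a field.

Automatic numbers have finite exponents \cite{AC06}, and explicit bounds for several of them were given in \cite{AR09}. Bugeaud \cite{Bu11} deduced from the nonvanishing of Hankel determinants \cite{APWW98} that the Thue--Morse numbers have exponent $2$. Coons \cite{Co13} obtained the same value for the sum of the reciprocals of the Fermat numbers, and Guo, Wu and Wen \cite{GWW14} for the regular paperfolding numbers. Bugeaud, Han, Wen and Yao \cite{BHWY16} corrected and extended the criterion of \cite{GWW14}, and treated the Stern numbers and several infinite families. Exact formulas in terms of the continued fraction of the series are due to Badziahin \cite{Ba19} and Rajchert \cite{Ra24}.

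All these exact values concern a single series satisfying a Mahler equation of the first order. Such series are not closed under addition or multiplication. For several series there are linear independence measures, such as those of V\"a\"an\"anen and Wu \cite{VW}, but we know of no earlier determination of the exponent of the square of a paperfolding number, or of its sum with a Thue--Morse number. Here we determine the exponents of all such combinations.

\subsection{The main result}
Let $\mathcal O=\Q(z)\cap\Z[[z]]$. A \emph{dyadic system} is an equation
\begin{equation}\label{system}
\mathbf f(z)=\bA(z)\,\mathbf f(z^2),
\end{equation}
where $\bA$ is a lower triangular matrix over $\mathcal O$, and each diagonal entry of $\bA$ has a positive constant term and at least one odd Taylor coefficient. A \emph{dyadic series} is a coordinate of a solution $\mathbf f\in\Z[[z]]^d$ of such a system. Examples are
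\begin{equation}\label{examples}
\prod_{n\geq0}\big(1+\varphi_1(z^{2^n})\big),\qquad
\sum_{n\geq0}\varphi_1(z^{2^n}),\qquad
\sum_{0\leq n_1<\dots<n_r}\varphi_1(z^{2^{n_1}})\cdots\varphi_r(z^{2^{n_r}}),
\end{equation}
with arbitrary $\varphi_i\in z\mathcal O$. Dyadic series are meromorphic in the unit disc. For an integer $b\geq2$, let $\mathcal K_b\subset\C$ be the field generated over $\Qb$ by the values $f(1/b)$, where $f$ runs over the dyadic series with no pole at $1/b$.

\begin{theorem}\label{main}
For every integer $b\geq2$ and every irrational real number $\theta\in\mathcal K_b$,
\begin{equation*}
\mu(\theta)=2.
\end{equation*}
\end{theorem}

For $f=\sum_{i\geq0}f_iz^i$, write $H_n(f)=\det(f_{i+j})_{0\leq i,j<n}$ and $H_0(f)=1$. The proof of Theorem \ref{main} starts from the following result, which takes the place of the computations of Hankel determinants in the earlier works.

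\begin{theorem}\label{hankel}
Let $f\in\Z[[z]]\setminus\Q(z)$ satisfy
\begin{equation}\label{first}
B(z)f(z)=A(z)+C(z)f(z^2),
\end{equation}
where $A,B,C\in\Z[z]$ and $C$ has an odd coefficient. Then the integers $n$ with $H_n(f)\neq0$ form an infinite sequence with bounded gaps.
\end{theorem}

\begin{remark}
The field $\mathcal K_b$ has infinite transcendence degree. Indeed, the numbers $\sum_nb^{-k2^n}$, $k=1,3,5,\dots$, are algebraically independent by Mahler's method (see \cite[Chapter 3]{Ni96}).
\end{remark}

\begin{remark}
Theorem \ref{main} does not extend to all automatic numbers, since $\sum_nb^{-k^n}$ has exponent $k$ (see \cite{Sh82}). The case $k=3$ shows that $z^2$ cannot be replaced by $z^3$ in \eqref{system}. The case $k=4$ shows that the diagonal entry $-1$ cannot be allowed, because $2\sum z^{4^n}=\sum z^{2^n}+\sum(-1)^nz^{2^n}$.
\end{remark}

\begin{remark}
By Theorem \ref{hankel}, the hypothesis on Hankel determinants in \cite[Theorem 2.1]{BHWY16}, which is the corrected form of \cite[Theorem 1]{GWW14}, holds for every irrational integer solution of $f=A/B+Cf(z^2)$ with $C\not\equiv0\pmod 2$. Reduction to a quadratic series over a finite field is Han's method \cite{Ha16,BHWY16,Ha26}. In \cite[Theorem 2.2]{BHWY16} it is applied under the assumption that $f$ is irrational modulo $4$. The new point in Theorem \ref{hankel} is that some power of $2$ always works.
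\end{remark}

\subsection{The paperfolding and Thue--Morse numbers}
The generating functions of the regular paperfolding, Thue--Morse and Stern sequences, and the series of the reciprocals of the Fermat numbers, are
\begin{align*}
F(z)&=\frac1z\sum_{n\geq0}\frac{z^{2^n}}{1-z^{2^{n+2}}},&
T(z)&=\prod_{n\geq0}(1-z^{2^n}),\\
S(z)&=\prod_{n\geq0}(1+z^{2^n}+z^{2^{n+1}}),&
\mathcal F(z)&=\sum_{n\geq0}\frac{z^{2^n}}{1+z^{2^n}}.
\end{align*}

\begin{corollary}
Let $b\geq2$. Every number obtained from $F(1/b)$, $T(1/b)$, $S(1/b)$, $\mathcal F(1/b)$ and real algebraic numbers by the four arithmetic operations is rational or has exponent $2$. In particular,
\begin{equation*}
\mu\big(\Phi(F(1/b))\big)=\mu\big(\Phi(T(1/b))\big)=2
\end{equation*}
for every nonconstant rational function $\Phi$ with real algebraic coefficients.
\end{corollary}

\begin{proof}
The series $zF$, $T$, $S$ and $\mathcal F$ are of the form \eqref{examples}, so Theorem \ref{main} applies. For the last assertion, recall that $F(1/b)$ and $T(1/b)$ are transcendental (see \cite{BHWY16}).
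\end{proof}

The paper is arranged as follows. Section 2 fixes the notation and lists the results we quote. Section 3 proves Theorem \ref{hankel}. In Section 4 we attach to $\theta$ a plane in a representation of a solvable Galois group. The orbit of this plane degenerates to a fixed plane, to which Theorem \ref{hankel} applies. In Section 5 we construct rational approximations and prove Theorem \ref{main}.

\section{Preliminaries}

We use the following notation and known facts.

\begin{itemize}
\item $\ord$ denotes the order of a Laurent series at $z=0$. For $f\in\Z[[z]]$, we write $\bar f$ for its reduction modulo $2$. The constants implied by $\ll$ never depend on the index $m$.

\item Let $k$ be a field. A pair $(U,V)$ of elements of $k((z))$ is \emph{badly approximable over $k$} if there is a constant $\kappa$ such that, for every $N\geq0$,
\begin{equation}\label{bad}
\ord(PU+QV)\leq2N+\kappa
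\end{equation}
whenever $P,Q\in k[z]$ have degree at most $N$ and are not both zero. This property is preserved if $U$ and $V$ are multiplied by the same nonzero series, or if one of them is multiplied by a nonzero rational function.

\item Let $\bA(z)$ be a matrix of rational functions which is regular and invertible at $0$, and put $\bA_m(z)=\bA(z)\bA(z^2)\cdots\bA(z^{2^{m-1}})$. Since $\bA(z^{2^m})=\bA(0)+O(|z|^{2^m})$, the matrices $\bA_m(z)\bA(0)^{-m}$ converge near $0$ to a holomorphic matrix $\Psi(z)$. We have $\Psi(0)=I$ and
\begin{equation}\label{psi}
\bA_m(z)=\Psi(z)\,\bA(0)^m\,\Psi(z^{2^m})^{-1}.
\end{equation}
A power series solution of \eqref{system} equals $\Psi(z)\mathbf f(0)$. Hence it converges near $0$, and \eqref{system} continues it meromorphically to the unit disc.

\item $\mathbb B$ is the group of invertible lower triangular complex $d\times d$ matrices.

\item[(F1)] An algebraic power series over $\C$ which satisfies a linear Mahler equation is rational \cite{Ni96,BCR13}.

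\item[(F2)] Let $\mathbf g(z)=\bA(z)\mathbf g(z^2)$, where $\bA\in GL_d(\Q(z))$ and the coordinates of $\mathbf g\in\Q[[z]]^d$ are linearly independent over $\Q(z)$. Let $\alpha$ be algebraic, $0<|\alpha|<1$, and let $\bA$ be regular and invertible at every point $\alpha^{2^m}$, $m\geq0$. Then the coordinates of $\mathbf g(\alpha)$ are linearly independent over $\Qb$. This theorem of Adamczewski and Faverjon \cite{AF17} builds on work of Nishioka and Philippon.

\item[(F3)] A connected algebraic subgroup $G$ of $\mathbb B$ defined over $\Q$ is split over $\Q$. Consequently, every $G$-torsor over an extension of $\Q$ has a rational point. Moreover, if $G$ acts over $\Q$ on a projective variety with a rational point, then it has a rational fixed point there \cite[\S15]{Bo91}.

\item[(F4)] (Subspace Theorem \cite[Chapter V]{Sc91}.) Let $L_1,\dots,L_n$ be independent linear forms in $n$ variables with algebraic coefficients, and let $\eta>0$. The vectors $\mathbf y\in\Z^n\setminus\{0\}$ with
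\begin{equation*}
\prod_{i=1}^n\Big(|L_i(\mathbf y)|\prod_{p\mid b}|y_i|_p\Big)\leq\|\mathbf y\|^{-\eta}
\end{equation*}
lie in finitely many proper subspaces of $\Q^n$.
\end{itemize}

\section{Hankel determinants}

In this section, $f$ satisfies the hypotheses of Theorem \ref{hankel}. We first show that $f$ is not a $2$-adic limit of rational functions. The last step of the proof is the classical rationality argument of Borel and Dwork.

\begin{lemma}\label{reduction}
We can write $f=R+2^au$ with $a\geq0$, $R\in\mathcal O$, $u\in\Z[[z]]$ and $\bar u\notin\mathbb F_2(z)$.
\end{lemma}

\begin{proof}
Assume the contrary. Let $e\geq1$ bound the degrees of $A,B,C$, and put $c=e+1$. Choose an odd $\ell$ such that all nonzero roots of $\bar C$ are $\ell$-th roots of unity. Put $W=1-z^\ell$ and
\begin{equation*}
\cE_n=\{P/W^n:\ P\in\Z[z],\ \deg P\leq(\ell+1)n\}\subset\mathcal O.
\end{equation*}
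These groups increase with $n$, and $\cE_n$ contains the integer polynomials of degree at most $n$. Also $\cE_n\cE_{n'}\subset\cE_{n+n'}$ and $\cE_n\cap2^j\Z[[z]]=2^j\cE_n$. The reduction $\bar\cE_n$ consists of the elements of $\mathbb F_2(z)$ whose poles lie among $\infty$ and the $\ell$-th roots of unity and have order at most $n$. Since $W(z^2)=-W^2(1-2/W)$, the binomial expansion gives
\begin{equation}\label{frob}
v\in\cE_n\quad\Longrightarrow\quad v(z^2)\in\cE_{2n+j}+2^j\Z[[z]]\qquad(j\geq0).
\end{equation}

(1) We construct by induction $v_i\in\cE_{c(i+1)}$ such that, for all $a\geq0$,
\begin{equation*}
f=R_a+2^au_a,\qquad R_a=\sum_{i<a}2^iv_i\in\cE_{ca},\qquad u_a\in\Z[[z]].
\end{equation*}
Suppose that $v_0,\dots,v_{a-1}$ are known. By \eqref{first},
\begin{equation*}
2^a\big(Bu_a-Cu_a(z^2)\big)=A-BR_a+C\sum_{i<a}2^iv_i(z^2).
\end{equation*}
Apply \eqref{frob} to $v_i$ with $j=a+1-i$. The right side is then congruent modulo $2^{a+1}$ to an element of $\cE_n$, where $n=2ca+e+2$. This element lies in $2^a\cE_n$, and therefore
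\begin{equation*}
\bar B\bar u_a+\bar C\bar u_a^2\in\bar\cE_n.
\end{equation*}
By our assumption, $\bar u_a$ is rational. It has no pole at $0$. At a finite pole of $\bar u_a$ where $\bar C\neq0$, the term $\bar C\bar u_a^2$ dominates. So all finite poles of $\bar u_a$ are $\ell$-th roots of unity. At a pole of order $k>e$, finite or not, $\bar C\bar u_a^2$ dominates as well, and $2k-e\leq n$. Thus every pole has order at most $(n+e)/2=c(a+1)$. We take for $v_a$ a lift of $\bar u_a$ to $\cE_{c(a+1)}$.

(2) For $a\geq1$, the Hankel matrices of $R_a$ have rank at most $(\ell+1)ca+1\leq c'a$, with $c'$ independent of $a$. Since $f\equiv R_a\pmod{2^a}$, at most $c'a$ elementary divisors of the Hankel matrix of order $n$ of $f$ are not divisible by $2^a$. Hence, if $n$ is large and $H_n(f)\neq0$, then
\begin{equation}\label{lower}
\log_2|H_n(f)|\geq\sum_{a\geq1}\max(0,n-c'a)\geq\frac{n^2}{3c'}.
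\end{equation}

(3) As $f$ is irrational, $B\neq0$. Write $f$ as a polynomial plus $z^Ng$, with $g\in\Z[[z]]$ and $N>\ord B$. Then $g=\varphi+z^N(C/B)g(z^2)$, where $\varphi$ is rational and regular at $0$. Iterating, we see that $f$ converges near $0$, and so it is meromorphic in the unit disc.

Given $0<\rho<1$, choose $Q\in\C[z]$ with $Q(0)=1$ such that $Qf$ is holomorphic for $|z|\leq\rho$. By column operations, all but the first $\deg Q$ columns of the Hankel matrix of $f$ may be replaced by those of $Qf$. This gives $|H_n(f)|\leq n!\,c_\rho^{\,n}\rho^{-2n^2}$ for a constant $c_\rho$. Taking $\rho$ close to $1$ and comparing with \eqref{lower}, we find that $H_n(f)=0$ for all large $n$. By Kronecker's theorem $f$ is rational, a contradiction.
\end{proof}

\begin{proposition}\label{firstbad}
The pair $(f,1)$ is badly approximable over $\Q$.
\end{proposition}

\begin{proof}
It suffices to treat $(u,1)$, with $u$ as in Lemma \ref{reduction}. The series $Bu-Cu(z^2)$ belongs to $\mathcal O$, so its reduction is rational. Since $\bar C\neq0$, it follows that $\bar u$ is a root of an irreducible quadratic $a_2X^2+a_1X+a_0$ with $a_i\in\mathbb F_2[z]$.

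Let $P,Q\in\Q[z]$ have degree at most $N$, not both zero. After scaling, they lie in $\Z[z]$ and $(\bar P,\bar Q)\neq(0,0)$. Then
\begin{equation*}
(\bar P+\bar Q\bar u)\big(a_2\bar P+(a_1+a_2\bar u)\bar Q\big)=a_2\bar P^2+a_1\bar P\bar Q+a_0\bar Q^2
\end{equation*}
is a nonzero polynomial of degree at most $2N+\max\deg a_i$. This bounds $\ord(\bar P+\bar Q\bar u)$, which is at least $\ord(P+Qu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hankel}]
Suppose that $H_n(f)\neq0$, as is the case for $n=0$. Then there are $P,Q\in\Q[z]$ with $\deg P<n$, $\deg Q\leq n$, $Q(0)=1$ and
\begin{equation*}
Qf-P=\gamma z^{2n+j}+O(z^{2n+j+1}),\qquad\gamma\neq0,\quad j\geq0.
\end{equation*}
By Proposition \ref{firstbad}, $j\leq\kappa$ with $\kappa$ independent of $n$. In the Hankel matrix of order $n+j+1$, column operations replace the last $j+1$ columns by those of $Qf$. The matrix becomes block triangular, and $H_{n+j+1}(f)=\pm\gamma^{j+1}H_n(f)\neq0$.
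\end{proof}

\section{The Galois group}

From now on we fix $b\geq2$ and an irrational real number $\theta\in\mathcal K_b$. We begin by writing $\theta$ as a quotient of two linear forms.

\begin{lemma}\label{setup}
There are a vector $\mathbf g\in\Q[[z]]^d$, a lower triangular matrix $\bA\in GL_d(\Q(z))$ with $\mathbf g(z)=\bA(z)\mathbf g(z^2)$, and a number $\alpha=b^{-2^{m_0}}$, with the following properties.
\begin{enumerate}
\item The coordinates of $\mathbf g$ are linearly independent over $\Q(z)$, and each has a nonzero polynomial multiple in $\Z[[z]]$.
\item Each diagonal entry of $\bA$ is positive at $0$ and has the form $\psi(z)t(z)/t(z^2)$, where $t\in\Q(z)^*$, $\psi\in\mathcal O$, $\psi(0)\neq0$ and $\bar\psi\neq0$.
\item $\mathbf g$, $\bA^{\pm1}$ and $\Psi^{\pm1}$ are holomorphic on a disc $\Delta$ of centre $0$ and radius less than $1$ which contains $\alpha$.
\item $\theta=\mathbf u\mathbf g(\alpha)/\mathbf v\mathbf g(\alpha)$ for some row vectors $\mathbf u,\mathbf v\in\Qb^d$.
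\end{enumerate}
\end{lemma}

\begin{proof}
Direct sums and Kronecker products of dyadic systems are dyadic systems. So $\theta=\phi_1(1/b)/\phi_2(1/b)$, where $\phi_1,\phi_2$ are holomorphic at $1/b$ and are $\Qb$-linear combinations of the coordinates $f_1,f_2,\dots$ of a solution of one dyadic system. Let $\psi_1,\psi_2,\dots$ be the diagonal entries of this system.

Let $\mathcal O_0\subset\Q(z)$ be the local ring at $0$, let $\Lambda$ be the $\mathcal O_0$-module spanned by the $f_i$, and let $\mathcal V_i$ be the $\Q(z)$-span of $f_1,\dots,f_i$. The module $\Lambda$ is free, and we choose a basis $\mathbf g$ adapted to the chain $\Lambda\cap\mathcal V_i$. The matrix of the dyadic system is invertible over $\mathcal O_0$. Hence the substitution $z\mapsto z^2$ preserves each $\mathcal V_i$, and maps $\Lambda$ onto a generating set of $\Lambda$. It follows that $\mathbf g(z)=\bA(z)\mathbf g(z^2)$ with $\bA\in GL_d(\mathcal O_0)$ lower triangular, and (1) holds.

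If $g_j\equiv tf_i\not\equiv0$ modulo $\mathcal V_{i-1}$, then the $j$-th diagonal entry of $\bA$ is $\psi_i(z)t(z)/t(z^2)$. It is a unit of $\mathcal O_0$, so $\ord t=0$, and its value at $0$ is $\psi_i(0)>0$. This proves (2). Property (3) holds for $m_0$ large.

Finally, $\phi_i(z)=\mathbf y_i(z)\mathbf g(z^{2^{m_0}})$ with row vectors $\mathbf y_i\in\Qb(z)^d$. A pole of $\mathbf y_i$ at $1/b$ would give a linear relation among the coordinates of $\mathbf g(\alpha)$, contrary to (F2). So (4) holds with $\mathbf u=\mathbf y_1(1/b)$ and $\mathbf v=\mathbf y_2(1/b)$.
\end{proof}

Put $z_m=\alpha^{2^m}$ and $\beta_m=1/z_m$. Thus $\beta_m$ is a power of $b$, and $\beta_{m+1}=\beta_m^2$. The next lemma is a form of the reduction of a difference system to its Galois group (compare \cite[Chapter 1]{PS97}). We give a direct proof, because we need everything to be defined over $\Q$.

\begin{lemma}\label{galois}
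There are a connected algebraic subgroup $G$ of $\mathbb B$ defined over $\Q$ and a lower triangular matrix $\Theta\in GL_d(\Q(z))$ such that:
\begin{enumerate}
\item $\widetilde\bA(z):=\Theta(z)\bA(z)\Theta(z^2)^{-1}$ belongs to $G(\Q(z))$;
\item $h_m:=\bA_m(\alpha)\Theta(z_m)^{-1}$ belongs to $G(\Q)$ for all large $m$;
\item for each nonzero $R\in\Q[G][z]$, we have $R(h_m,z_m)\neq0$ for all large $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvalues of $\bA(0)$ are positive, so the principal logarithm defines $\bA(0)^s\in\mathbb B$ for $s\in\C$. Let $X_0$ be the Zariski closure in $\mathbb B\times\C$ of
\begin{equation*}
\{(\bA(0)^s\Psi(z)^{-1},z):\ s\in\C,\ z\in\Delta\}.
\end{equation*}
It is irreducible, being the closure of a holomorphic image of $\C\times\Delta$. We let $\mathbb B$ act on the first factor by left multiplication. We claim:

\smallskip
$(\ast)$ \emph{Let $x\in\mathbb B$ and $0\neq\zeta\in\Delta$. A regular function $R$ on $\mathbb B\times\C$ which does not vanish identically on $xX_0$ is nonzero at $(x\bA(0)^m\Psi(\zeta^{2^m})^{-1},\zeta^{2^m})$ for all large $m$.}
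\smallskip

Indeed, $R(x\bA(0)^s\Psi(z)^{-1},z)$ is a finite sum $\sum\lambda^ss^kR_{\lambda,k}(z)$, with $\lambda>0$ and with holomorphic $R_{\lambda,k}$ not all zero. Among the terms for which $\ord R_{\lambda,k}$ is least, take the one with $(\lambda,k)$ lexicographically largest. At $s=m$, $z=\zeta^{2^m}$, it dominates all the others as $m\to\infty$. This proves $(\ast)$.

Let $X=\Psi(\alpha)X_0$. By \eqref{psi} and $(\ast)$, $X$ is the Zariski closure of the rational points $(\bA_m(\alpha),z_m)$. Hence $X$ and its stabilizer $G=\{h\in\mathbb B:hX=X\}$ are defined over $\Q$. By \eqref{psi}, the map $\tau(x,z)=(x\bA(z),z^2)$ sends $X$ into $X$ wherever it is defined. Let $(x,\zeta)\in X$ with $0\neq\zeta\in\Delta$. All the points $\tau^m(x,\zeta)$ lie in $X$, so $(\ast)$ gives $x\Psi(\zeta)X_0\subset X$. Equality holds by dimension, and thus $x\Psi(\zeta)\Psi(\alpha)^{-1}\in G$. Therefore the fibre of $X$ over $\zeta$ is
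\begin{equation}\label{fibre}
X_\zeta=G\,\Psi(\alpha)\Psi(\zeta)^{-1}.
\end{equation}

Suppose that $G$ is not connected. Unipotent groups are connected in characteristic $0$, so the image of $G$ in the diagonal torus is not connected. Hence there is a character $\chi$ of $\mathbb B$ such that $\chi(G)$ is finite and nontrivial. By \eqref{fibre}, $\chi$ takes finitely many values on each $X_\zeta$. It follows that $\chi(\bA(0)^s)=1$ for all $s$, and that the image of $X$ under $(\chi,z)$ is a curve. So $\chi(\Psi(z))$ is an algebraic function. It satisfies $\chi(\Psi(z))=\chi(\bA(z))\chi(\Psi(z^2))$, and is therefore rational by (F1). The identity $\chi(x)\chi(\Psi(z))=\chi(\Psi(\alpha))$ holds on a dense subset of $X$, hence on $X$. This forces $\chi(G)=1$, a contradiction.

By \eqref{fibre}, the generic fibre of $X$ is a $G$-torsor over $\Q(z)$. By (F3) it has a rational point $\Theta(z)$, and $X_\zeta=G\,\Theta(\zeta)$ for all but finitely many $\zeta\in\C$. Now (1) follows from $\tau(X)\subset X$, (2) from $(\bA_m(\alpha),z_m)\in X$, and (3) from $(\ast)$.
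\end{proof}

Let $\mathbf w=\Theta\mathbf g$. Its coordinates are convergent Laurent series with rational coefficients, linearly independent over $\Q(z)$. We have
\begin{equation}\label{wm}
\mathbf w(z)=\widetilde\bA(z)\mathbf w(z^2),\qquad h_m\mathbf w(z_m)=\mathbf g(\alpha).
\end{equation}
To row vectors $\mathbf u,\mathbf v$ we attach the series
\begin{equation}\label{UV}
U(h,z)=\mathbf u\,h\,\mathbf w(z),\qquad V(h,z)=\mathbf v\,h\,\mathbf w(z),
\end{equation}
whose coefficients are regular functions of $h\in G$.

\begin{proposition}\label{generic}
If $\mathbf u,\mathbf v\in\Q^d$ are linearly independent, then $(U,V)$ is badly approximable over the function field $\Q(G)$.
\end{proposition}

\begin{proof}
The group $G$ acts from the right on the Grassmannian of planes of row vectors. By (F3), the closure of the orbit of $\langle\mathbf u,\mathbf v\rangle$ contains a plane $\Pi$ which is defined over $\Q$ and fixed by $G$. Choose a rational basis $\mathbf u',\mathbf v'$ of $\Pi$ whose last nonzero coordinates have indices $i>j$ respectively. Put $U'=\mathbf u'\mathbf w$ and $V'=\mathbf v'\mathbf w$. The quotient $U'/V'$ is not a rational function.

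The lower triangular matrix $\widetilde\bA$ preserves $\Pi$. Writing $a_i,a_j$ for its diagonal entries of indices $i,j$, we obtain from \eqref{wm}
\begin{equation*}
V'(z)=a_jV'(z^2),\qquad U'(z)=a_iU'(z^2)+r_0V'(z^2),\qquad r_0\in\Q(z).
\end{equation*}
The entries $a_i,a_j$ are still of the form $\psi(z)t(z)/t(z^2)$ described in Lemma \ref{setup}(2). With $\psi,t$ corresponding to $a_j$, the nonzero Laurent series $y=V'/t$ satisfies $y=\psi y(z^2)$. Hence $\ord y=0$, $\psi(0)=1$, and $y/y(0)=\prod_n\psi(z^{2^n})$ is a unit of $\Z[[z]]$. Together with Lemma \ref{setup}(1), this shows that $f=rU'/V'$ lies in $\Z[[z]]$ for some $r\in\Q(z)^*$.

We now have $f=\varphi+\omega f(z^2)$, where $\varphi\in\Q(z)$ and $\omega=a_ir(z)/(a_jr(z^2))$. The $2$-adic Gauss norm of $\omega$ is $1$, so $\omega=C_0/B_0$ with $B_0,C_0\in\Z[z]$ nonzero modulo $2$. The series $B_0f-C_0f(z^2)$ belongs to $\mathcal O$, so it is a quotient of integer polynomials whose denominator is nonzero modulo $2$. Clearing this denominator gives an equation \eqref{first} with $\bar C\neq0$. By Proposition \ref{firstbad}, $(U',V')$ satisfies \eqref{bad} for some integer $\kappa$.

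Fix $N$, and consider the planes $\langle\mathbf x,\mathbf y\rangle$ for which the linear map
\begin{equation*}
(P,Q)\longmapsto P\cdot\mathbf x\mathbf w+Q\cdot\mathbf y\mathbf w\pmod{z^{2N+\kappa+1}}
\end{equation*}
is injective on pairs of degree at most $N$. They form a Zariski open set. It contains $\Pi$, so it meets the orbit of $\langle\mathbf u,\mathbf v\rangle$. Hence, for $(\mathbf x,\mathbf y)=(\mathbf uh,\mathbf vh)$, some maximal minor of this map is a nonzero element of $\Q[G]$. This is \eqref{bad} for $(U,V)$ over $\Q(G)$, with the same $\kappa$ for all $N$.
\end{proof}

\section{Rational approximation}

Let $\cA_D\subset\Q[G]$ be the space of functions given by polynomials of degree at most $D$ in the matrix entries, and let $n_D=\dim\cA_D$. For large $D$, $n_D$ is a polynomial in $D$, so $n_{D+1}/n_D\to1$. We fix a basis of each $\cA_D$ consisting of monomials.

The entries of $\bA(z_j)$ have logarithmic height $O(2^j)$, so those of $h_m$ have logarithmic height $O(2^m)$. Let $d_m$ be their least common denominator, and let $\mathbf e_{D,m}\in\Z^{n_D}$ be the vector of values at $h_m$ of the basis of $\cA_D$, multiplied by $d_m^D$. For each $D$ there is an integer $c=c(D)\geq1$ such that, for large $m$,
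\begin{equation}\label{height}
\|\mathbf e_{D,m}\|\leq\beta_m^c,\qquad\|\mathbf e_{D+1,m}\|\leq\beta_m^c,\qquad d_m^{D+1}\leq\beta_m^c.
\end{equation}

We first treat rational $\mathbf u,\mathbf v$, by means of Pad\'e type approximants with coefficients in $\cA_D$. The point is that $D$ stays fixed while the degree in $z$ grows. Auxiliary polynomials in the entries of $\bA_m(\alpha)$ are used in \cite{AF23}, and the construction is analogous to the graded Pad\'e approximants of \cite{Ch84,FR} for $E$-functions.

\begin{proposition}\label{rational}
If $\theta=\mathbf u\mathbf g(\alpha)/\mathbf v\mathbf g(\alpha)$ with $\mathbf u,\mathbf v\in\Q^d$, then $\mu(\theta)=2$.
\end{proposition}

\begin{proof}
Since $\theta$ is irrational, $\mathbf u$ and $\mathbf v$ are independent, and Proposition \ref{generic} applies. Fix $0<\varepsilon<1/4$, and then $D$ with $n_{D+1}\leq(1+\varepsilon/8)n_D$. For large $N$, put $M=\lfloor(2-\varepsilon)N\rfloor$. Let $\mathcal S_N$ be the space of pairs $(P,Q)\in\cA_D[z]^2$ of degree at most $N$ with $\ord(PU+QV)\geq M$. The coefficients of $PU+QV$ lie in $\cA_{D+1}$, so
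\begin{equation}\label{dim}
\dim_\Q\mathcal S_N\geq2Nn_D-(M+O(1))n_{D+1}\geq\big(\tfrac34\varepsilon N-O(1)\big)n_D.
\end{equation}

We claim that, for large $N$, $\mathcal S_N$ contains two pairs with $P_1Q_2-P_2Q_1\neq0$. Otherwise all its elements have the form $R\cdot(P_0,Q_0)$, where $R\in\Q(G)[z]$ and $P_0,Q_0$ are fixed coprime elements of $\Q(G)[z]$. Let $N_0=\max(\deg P_0,\deg Q_0)$. By \eqref{bad},
\begin{equation*}
\deg R\leq N-N_0,\qquad\ord R\geq\max(0,M-2N_0-\kappa)\geq\frac{M-\kappa}2-N_0.
\end{equation*}
So the $\Q(G)$-span of $\mathcal S_N$ has dimension $k\leq\frac12\varepsilon N+O(1)$. Its elements are determined by $k$ suitably chosen coefficients of $(P,Q)$. Hence $\dim_\Q\mathcal S_N\leq kn_D$, which contradicts \eqref{dim}.

Scale these two pairs so that their coefficients have integer coordinates in the basis of $\cA_D$. For $i=1,2$, define the integers
\begin{equation*}
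p_i=d_m^D\beta_m^NP_i(h_m,z_m),\qquad q_i=d_m^D\beta_m^NQ_i(h_m,z_m).
\end{equation*}
By \eqref{wm}, $U(h_m,z_m)=\mathbf u\mathbf g(\alpha)$ and $V(h_m,z_m)=\mathbf v\mathbf g(\alpha)$. Moreover, $P_iU+Q_iV$ is a combination of the basis of $\cA_{D+1}$ with convergent series of order at least $M$ as coefficients. So \eqref{height} gives $|p_i|\ll\beta_m^{N+c}$ and $|p_i\theta+q_i|\ll\beta_m^{N+c-M}$. Fix $N_1>(c+2)/\varepsilon$ large enough. By Lemma \ref{galois}(3), for $N_1\leq N\leq2N_1$ and all large $m$, the number $Y=\beta_m^N$ satisfies
\begin{equation}\label{forms}
p_1q_2-p_2q_1\neq0,\qquad|p_i|\leq Y^{1+\varepsilon},\qquad|p_i\theta+q_i|\leq Y^{-1+2\varepsilon}.
\end{equation}

The logarithms of consecutive numbers $Y$ have ratio at most $1+\varepsilon$. Given $p/q$ with $q$ large, take the least $Y$ with $Y^{1-2\varepsilon}\geq2q$, so that $Y\leq(2q)^{(1+\varepsilon)/(1-2\varepsilon)}$. By \eqref{forms}, $pp_i+qq_i\neq0$ for some $i$, and
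\begin{equation*}
1\leq|q(p_i\theta+q_i)-p_i(q\theta-p)|\leq\tfrac12+Y^{1+\varepsilon}|q\theta-p|.
\end{equation*}
Hence $\mu(\theta)\leq1+(1+\varepsilon)^2/(1-2\varepsilon)$. We let $\varepsilon\to0$.
\end{proof}

To allow algebraic coefficients we need one more lemma. It follows the way Corvaja and Zannier \cite{CZ02} apply the Subspace Theorem to values of power series.

\begin{lemma}\label{subspace}
Let $L_1,\dots,L_r$ be row vectors of length $n$ whose entries are convergent power series with algebraic coefficients, and assume that $L_1(0),\dots,L_r(0)$ are linearly independent. Let $K,M$ be positive integers with $rM>nK$. Suppose that, for infinitely many $m$, we are given nonzero vectors $\mathbf x_m\in\Z^n$ with
\begin{equation*}
\|\mathbf x_m\|\ll\beta_m^K,\qquad|L_i(z_m)\mathbf x_m|\ll\beta_m^{K-M}\quad(1\leq i\leq r).
\end{equation*}
Then there is a nonzero row vector $R\in\Q[z]^n$ such that $R(z_m)\mathbf x_m=0$ for infinitely many of these $m$.
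\end{lemma}

\begin{proof}
The hypotheses remain true if $L_i$ is replaced by its truncation $\sum_{k<M}L_{i,k}z^k$. For a large integer $J$, consider
\begin{equation*}
\mathbf y=(\mathbf y_0,\dots,\mathbf y_{J-1})\in\Z^{nJ},\qquad\mathbf y_j=\beta_m^{J-j}\mathbf x_m.
\end{equation*}
For $j\leq J-M$, take the $r$ forms $\sum_kL_{i,k}\mathbf y_{j+k}$, and $n-r$ coordinates of $\mathbf y_j$ which complete the $L_{i,0}$ to a basis. For $j>J-M$, take all coordinates of $\mathbf y_j$. These $nJ$ forms are independent. The $r$ special forms of index $j$ are $\ll\beta_m^{J-j+K-M}$, and the other forms of index $j$ are $\ll\beta_m^{J-j+K}$. The factors $\beta_m^{J-j}$ are cancelled by the absolute values at the primes dividing $b$. So the product in (F4) is
\begin{equation*}
\ll\beta_m^{nKJ-rM(J-M+1)}\leq\beta_m^{-1}
\end{equation*}
if $J$ is large enough. Since $\|\mathbf y\|\ll\beta_m^{J+K}$, infinitely many of the vectors $\mathbf y$ satisfy one nontrivial relation $\sum_jR_j\mathbf y_j=0$ with $R_j\in\Q^n$. We take $R=\sum_jR_jz^j$.
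\end{proof}

We are ready to prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathbf u,\mathbf v\in\Qb^d$ be as in Lemma \ref{setup}, define $U,V$ by \eqref{UV}, and put $\nu=\min(\ord U,\ord V)$. Suppose that, for some $\delta>0$, infinitely many fractions satisfy
\begin{equation}\label{good}
|\theta-p/q|<q^{-2-\delta}.
\end{equation}
We show that $\mathbf u,\mathbf v$ can then be replaced by rational vectors, which contradicts Proposition \ref{rational}.

Fix $D$ with $(2+\delta)n_{D-1}>2n_D$. Below, $c_1,c_2,\dots$ are positive integers independent of $m$ and of the large integer $N$. For each solution of \eqref{good} with $q$ large, there is an $m$ with $\beta_m^N\leq q<\beta_m^{2N}$. Passing to a subsequence, we may assume that these $m$ are distinct and that $\beta_m^k\leq q<\beta_m^{k+1}$ for a fixed integer $k\geq N$.

(1) Let $\mathbf x_m=(p\,\mathbf e_{D,m},\,q\,\mathbf e_{D,m})\in\Z^{2n_D}$. For each element $e$ of the basis of $\cA_{D-1}$, expand the pair $z^{-\nu}e\cdot(V,-U)$ in the basis of $\cA_D$. This gives a row vector $L_e$ of length $2n_D$. The vectors $L_e(0)$ are independent, because $\Qb[G]$ is an integral domain. By \eqref{wm}, \eqref{height} and \eqref{good}, we have $\|\mathbf x_m\|\ll\beta_m^{k+c_1}$ and
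\begin{equation*}
|L_e(z_m)\mathbf x_m|=\beta_m^{\nu}\,d_m^D\,|e(h_m)|\,|\mathbf v\mathbf g(\alpha)|\,|p-q\theta|\ll\beta_m^{c_1-(1+\delta)k}.
\end{equation*}
If $N$ is large, Lemma \ref{subspace} applies with $K=k+c_1$ and $M=\lfloor(2+\delta)k\rfloor$. We obtain $P,Q\in\cA_D[z]$, not both zero, such that
\begin{equation}\label{relation}
pP(h_m,z_m)+qQ(h_m,z_m)=0
\end{equation}
for infinitely many $m$. Dividing by a power of $z$, we may assume that $\min(\ord P,\ord Q)=0$.

(2) Put $E=PU+QV$. For these $m$, \eqref{relation} and \eqref{good} give
\begin{equation*}
d_m^{D+1}|E(h_m,z_m)|=d_m^{D+1}\,|P(h_m,z_m)|\,|\mathbf v\mathbf g(\alpha)|\,|\theta-p/q|\ll\beta_m^{c_2-2N}.
\end{equation*}
Suppose that $E\neq0$, and let $t=\ord E$. Expanding $z^{-t}E$ in the basis of $\cA_{D+1}$ gives a row vector $L$ with $L(0)\neq0$ and $|L(z_m)\mathbf e_{D+1,m}|\ll\beta_m^{c_2+t-2N}$. By Lemma \ref{galois}(3), the conclusion of Lemma \ref{subspace} is false for the vectors $\mathbf e_{D+1,m}$. Taking $r=1$ and $K=c$ in that lemma, we conclude that $2N-t-c_2+c\leq n_{D+1}c$. So in all cases
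\begin{equation*}
\ord E\geq2N-c_3.
\end{equation*}

(3) Let $\sigma\in\operatorname{Gal}(\Qb/\Q)$. Since $P$, $Q$, $G$ and $\mathbf w$ are defined over $\Q$, the series $E^\sigma=PU^\sigma+QV^\sigma$ has the same order as $E$. Put $\Omega=UV^\sigma-U^\sigma V$. Then
\begin{equation*}
P\Omega=EV^\sigma-E^\sigma V,\qquad Q\Omega=UE^\sigma-U^\sigma E,
\end{equation*}
and hence $\ord\Omega\geq2N-c_3+\nu$. As $\Omega$ does not depend on $N$, it is zero. Evaluating at $(h_m,z_m)$ and using \eqref{wm}, we find that
\begin{equation*}
\mathbf u^\sigma\mathbf g(\alpha)=\theta\,\mathbf v^\sigma\mathbf g(\alpha)\qquad\text{for every }\sigma.
\end{equation*}

Let $\mathbb K$ be a number field containing the entries of $\mathbf u$ and $\mathbf v$, and let $\Tr$ be the trace from $\mathbb K$ to $\Q$, applied to each entry. For all $\gamma\in\mathbb K$ we obtain
\begin{equation*}
\Tr(\gamma\mathbf u)\,\mathbf g(\alpha)=\theta\,\Tr(\gamma\mathbf v)\,\mathbf g(\alpha).
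\end{equation*}
The vector $\mathbf v$ is a $\mathbb K$-linear combination of the vectors $\Tr(\gamma\mathbf v)$, so $\Tr(\gamma\mathbf v)\,\mathbf g(\alpha)\neq0$ for some $\gamma$. Proposition \ref{rational} now gives $\mu(\theta)=2$, contrary to \eqref{good}. This proves the theorem.
\end{proof}

\end{document}
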